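\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Proof}{{\em Proof. }}
\newcommand{\QED}{\hfill$\Box$\medskip}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\CT}{{\rm CT}}
\newcommand{\pt}{{\rm pt}}
\newcommand{\vt}{\vartheta}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cT}{{\cal T}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cD}{{\cal D}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{opr}[prop]{Definition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{rem}[prop]{Remark}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{exam}[prop]{Example}
\title{Quantum Cohomology Rings of Fano Manifolds with Maximal Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
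\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a Fano manifold having a simple normal crossing anticanonical divisor $D$ with connected strata, one of which is a point. If the even cohomology of $X$ is generated by divisors, we determine all relations in its quantum cohomology ring. They are the classical limits of the linear recurrences satisfied by the normalized numbers of rational curves that pass through a general point and meet $D$ at prescribed points of their domain. For a toric Fano manifold these numbers equal $1$, and one obtains Batyrev's presentation. The main step is the nondegeneracy of the trace form on the mirror algebra of $(X,D)$, which we prove by Frobenius splitting, without assuming that $X\setminus D$ contains a torus.
\end{abstract}

\section{Introduction}

Batyrev \cite{Ba} attached to a projective toric manifold a ring given by linear and binomial relations, and identified it with the quantum cohomology ring. His argument (\cite{Ba}, Section 9) has two parts. A map from ${\bf CP}^1$ to a toric manifold is determined by the preimages of the toric divisors and the image of one point. The relations extracted from this count, together with the linear ones, are then all the relations.

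For toric Fano manifolds the presentation was proved by Givental \cite{Gi1}. Without the Fano condition it can fail \cite{Sp}, and corrected versions are now known for all projective toric manifolds \cite{MT,FOOO,GW,Ir1,CCIT2}. Our aim is to show that Batyrev's principle does not depend on a torus action.

Throughout, $H(Y)$ is the even cohomology of $Y$ with complex coefficients, graded by half the usual degree, and $QH(Y)$ is its small quantum deformation.

\begin{opr}
{\rm Let $X$ be a Fano manifold of dimension $d\geq 1$, and let $D=D_1+\cdots+D_m$ be an anticanonical divisor with simple normal crossings. We call $(X,D)$ a {\em maximal Fano pair} if every intersection $D_I=\bigcap_{i\in I}D_i$ is connected or empty, and some $D_I$ is a point.}
\end{opr}

Let ${\sf P}$ be the monoid of lattice points in the Mori cone of $X$. Let $\Lambda=\C[{\sf P}]$, with monomials $Q^\beta$ and maximal monomial ideal $\fm$. Put
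\[ \beta_i=D_i\cdot\beta,\qquad \bar\beta=(\beta_1,\ldots,\beta_m),\qquad |\beta|=\textstyle\sum_i\beta_i .\]

\begin{opr}
{\rm Put $N_0=1$. For $\beta\neq0$ with all $\beta_i\geq0$ put
\[ N_\beta=\beta_1!\cdots\beta_m!\,\langle\psi^{|\beta|-2}\pt\rangle_{0,1,\beta}, \]
which is zero if $|\beta|=1$. Define a $\Lambda$-linear map $\Tr:\Lambda[\vt_1,\ldots,\vt_m]\to\Lambda$ and a series $\Pi$ by
\[ \Tr(\vt^a)=\sum_{\bar\beta=a}N_\beta Q^\beta,\qquad
\Pi=\Tr\big(e^{(\vt_1+\cdots+\vt_m)/z}\big)=\sum_\beta\frac{N_\beta\,Q^\beta}{\beta_1!\cdots\beta_m!\,z^{|\beta|}} .\]}
\end{opr}

These numbers are enumerative (Mandel \cite{Ma}; Johnston \cite{J1}, Section 1). For $|\beta|\geq2$, the number $N_\beta$ counts the maps $f:{\bf CP}^1\to X$ of class $\beta$ for which each $f^*D_i$ is a prescribed general divisor and one further point has a prescribed general image.

\begin{opr}
{\rm For $h\in H^2(X,\C)$ put $\theta_hQ^\beta=(h\cdot\beta)Q^\beta$. Let $\cD$ be the algebra generated by $\Lambda[z]$ and the operators $z\theta_h$. A {\em recurrence} is an element of $\cD$ that annihilates $\Pi$. Its {\em limit} is the element of $\Lambda\otimes{\rm Sym}\,H^2(X,\C)$ obtained by substituting $z\theta_h\mapsto h$ and $z\mapsto0$.}
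\end{opr}

We prove the following statements for a maximal Fano pair $(X,D)$.
\medskip

{\bf I}: Let $\fa$ be the ideal of all $g\in\Lambda[\vt]$ such that $\Tr(gg')=0$ for every $g'$. Then $R=\Lambda[\vt]/\fa$ is a flat deformation of the Stanley--Reisner ring of $D$, and $g(D_1,\ldots,D_m)=0$ in $QH(X)$ for all $g\in\fa$ (Proposition \ref{R}, Theorem \ref{nondeg}). The ring $R$ is the mirror algebra of Gross and Siebert, whose trace form is therefore nondegenerate (Corollary \ref{GS}).
\medskip

{\bf II}: Assume that $H(X)$ is generated by divisors, which is automatic for $d\leq3$. Then (Theorem \ref{main})
\[ QH(X)\;\cong\;\big(\Lambda\otimes{\rm Sym}\,H^2(X,\C)\big)\big/(\mbox{limits of all recurrences}). \]

{\bf III}: Under the same assumption the quantum connection on $H(X)$ is irreducible. The cup product and the numbers $N_\beta$ determine all genus zero Gromov--Witten invariants of $X$ with even insertions (Corollary \ref{all}).
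\medskip

In the toric case $\fa$ is Batyrev's binomial ideal, and II is his presentation (Example \ref{toric}). In general the fibers of ${\rm Spec}\,R$ can be singular. Statement II holds over the whole ring $\Lambda$, and it includes the local factors of $QH(X)$ that lie over singular points (Example \ref{flag}).

The closest earlier results are the following. Mandel and Johnston \cite{Ma,J1,J2} identified $\Pi$, which is one component of Givental's $J$-function, with a period of the mirror algebra of \cite{GS}. Johnston \cite{J2} asks whether the other components can be described by logarithmic invariants. Statement III answers this for our class of manifolds. Nondegeneracy of the trace belongs to the Frobenius structure conjecture of Gross, Hacking and Keel \cite{GHK}. Keel and Yu \cite{KY} proved it when $X\setminus D$ contains a dense torus, and the general case is left open in \cite{J1}. By symplectic methods, Smith \cite{Sm2} obtains direct factors of $QH(X)$ from Lagrangian tori, and Borman, Sheridan and Varolgunes \cite{BSV} exhibit $QH(X)$ as a deformation of symplectic cohomology. Deforming the Stanley--Reisner ring of a normal crossing divisor was suggested in \cite{Sm1}.

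We do not treat manifolds that are not Fano, or more singular divisors $D$. When $H(X)$ is not generated by divisors, we do not know whether every recurrence annihilates the whole $J$-function. Theorem \ref{perp} is what we can prove in that case.

The paper is organized as follows. Sections 2 and 3 recall facts about the strata of $D$ and about Givental's cones. Section 4 compares the cone of a manifold with the cone of a divisor. In Section 5 we apply this to all strata and construct $R$. In Section 6 we attach a trace to each stratum, and in Section 7 we prove nondegeneracy. Section 8 contains the proofs of II and III, and Section 9 gives examples.

\section{Strata of a maximal Fano pair}

A subset $I\subset\{1,\ldots,m\}$ is a {\em face} if $D_I\neq\emptyset$, where $D_\emptyset=X$. Faces with $d$ elements are called {\em maximal} and are denoted by $\sigma$. Faces with $d-1$ elements are called {\em walls}. The Stanley--Reisner ring $SR$ has a basis of monomials $\vt^k$ whose support is a face, and all other monomials vanish in it.

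By adjunction, $\sum_{j\notin I}D_j|_{D_I}$ is anticanonical on $D_I$. On a projective manifold with a simple normal crossing anticanonical divisor, any two minimal strata are ${\bf P}^1$-linked (\cite{Ko}, Theorem 4.40). In particular, if one minimal stratum is a point, then all are points, and any two are joined by a chain of one-dimensional strata. Applying this to each $D_I$ gives:

\begin{prop}\label{strata}
Every face lies in a maximal face, and every wall lies in exactly two. Any two maximal faces containing a face $J$ are joined by a chain of maximal faces in which consecutive ones share a wall containing $J$.
\end{prop}

If $|I|<d$, the anticanonical class of $D_I$ is effective and nonzero. Hence $D_I$ is uniruled \cite{MM}.

\section{Givental's cones}

Let $Y$ be a projective manifold. We write $\langle A\rangle$ for the component of $A$ in $H^0(Y)$. Let ${\sf N}$ be the monoid of lattice points in a strictly convex rational polyhedral cone, with its natural partial order. Fix a homomorphism from the effective curve classes of $Y$ to ${\sf N}$ that kills no nonzero class. For $u=\sum_{\gamma\neq0}u_\gamma Q^\gamma$ with $\gamma\in{\sf N}$ and $u_\gamma\in H(Y)[z]$, put
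\[ K(u)=\sum_{n,\gamma}\frac{Q^\gamma}{n!}\,{\rm ev}_{0*}\Big(\frac{\prod_{i=1}^n{\rm ev}_i^*u(-\psi_i)}{z-\psi_0}\cap[\overline M_{0,n+1}(Y,\gamma)]^{\rm vir}\Big), \]
where the sum is over curve classes. The {\em cone} $\cL_Y$ consists of the series $f=z+u+K(u)$. The coefficient $K(u)_\gamma$ contains only negative powers of $z$, and depends only on the $u_{\gamma'}$ with $\gamma'<\gamma$. Give $z$ degree $1$, and grade ${\sf N}$ by an extension of $c_1(Y)$, when there is one. If $u$ is homogeneous of degree $1$, then so is $K(u)$.

For $n\in\Z$ put
\[ (x)_n=\prod_{j=1}^n(x+jz)\quad(n\geq0),\qquad \frac1{(x)_n}=\prod_{j=n+1}^0(x+jz)\quad(n<0). \]
In the following facts from \cite{Gi2,CG,CCIT1}, $L$ is a divisor class and $\theta$ is an additive function on ${\sf N}$ that extends the degree of $L$ on curves. It acts by $\theta Q^\gamma=\theta(\gamma)Q^\gamma$.

\begin{itemize}
\item[(C1)] The tangent space $T_f$ consists of the series $g+dK_u(g)$, where $g$ has coefficients in $H(Y)[z]$. It contains $f/z$, and it is stable under $z$ and $L+z\theta$.
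\item[(C2)] The operator $\exp(G(L+z\theta,z)/z)$ preserves $\cL_Y$. Here $G(x,z)$ is a power series without constant term in a formal parameter killed by $\theta$, with coefficients in $\C[x,z]$. (By (C1), the corresponding linear vector field is tangent to the cone.)
\item[(C3)] The cone of a point consists of the series $ze^{w/z}\zeta$. Here $w$ is independent of $z$ and has no constant term, while $\zeta$ has constant term $1$ and coefficients in $\C[z]$.
\item[(C4)] Let $\C^*$ act on line bundles $L_k$ with weights $w_k=\pm\lambda$. If $f\in\cL_Y$, then $\sum_\gamma f_\gamma Q^\gamma/\prod_k(L_k+w_k)_{\theta_k(\gamma)}$, expanded at $z=0$, lies on the cone of the theory twisted by the inverse equivariant Euler class of $\bigoplus L_k$.
\end{itemize}

Fact (C4) is usually stated for the $J$-function, but its proof applies to any $f$. Solve $g_k(x,z)-g_k(x-z,z)=-\log(1+x/w_k)$ in powers of $1/\lambda$. By the quantum Riemann--Roch theorem \cite{CG}, the twisted cone is $\exp(-\sum g_k(L_k,z))\cL_Y$, with $Q^\gamma$ rescaled by $\prod w_k^{-\theta_k(\gamma)}$. By (C2), $\exp(\sum g_k(L_k+z\theta_k,z))f$ lies on $\cL_Y$. The two statements together give (C4).

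\section{Restriction to a smooth divisor}

The components of $D$ need not be nef, so we need a form of the quantum Lefschetz theorem without positivity. The proof combines the master space of Fan and Lee \cite{FL} with the recursion method of Givental \cite{Gi1} and Brown \cite{Br}; compare also \cite{Ir2}.

Let $\iota:Z\to Y$ be a smooth divisor, possibly empty. We denote its class by $Z$ as well. Let $n:{\sf N}\to\Z$ be an additive function extending the degree of $Z$ on curves.

\begin{opr}
{\rm Elements $A\in H(Y)[z^{\pm1}]$ and $B\in H(Z)[z^{\pm1}]$ are {\em $n$-compatible} if
\begin{equation}\label{compat}
B=(Z)_n\,\iota^*A\quad(n\geq0),\qquad A=\iota_*\Big(B\prod_{j=1}^{-n-1}(Z-jz)\Big)\quad(n<0).
\end{equation}}
\end{opr}

Both $\iota_*\iota^*$ and $\iota^*\iota_*$ are multiplication by $Z$. Hence an $n$-compatible pair satisfies, for $h\leq n$,
\begin{align}
A\prod_{j=h+1}^n(Z+jz)&=\iota_*\Big(B\prod_{j=h+1}^{-1}(Z+jz)\Big)&&\mbox{if }h<0,\label{id1}\\
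(Z)_k\,\iota^*A\prod_{j=h+1}^n(Z+jz)&=B\prod_{j=h+1}^k(Z+jz)&&\mbox{if }k\geq\max(h,0).\label{id2}
\end{align}

\begin{prop}\label{QL}
Let $A\in\cL_Y$, $B\in\cL_Z$ and $0\neq\delta\in{\sf N}$. Assume that $A_\beta$ and $B_\beta$ are $n(\beta)$-compatible for all $\beta<\delta$. Then $A_\delta$ and $B_\delta$ satisfy $(\ref{compat})$ with $n=n(\delta)$, up to a polynomial in $z$.
\end{prop}

\Proof
{\em Step 1: the master space.} Let $M$ be the blow-up of $Y\times\C$ along $Z\times0$, with exceptional divisor $E$. Let $\C^*$ act on $\C$ with weight $\lambda$, and put $\nu=\lambda-Z$. The fixed locus consists of a copy of $Y$ with normal class $\nu$, and a copy of $Z$ with normal classes $-\nu$ and $\lambda$. They are joined by the fibers of $E\to Z$. A pair of polynomials $(F^Y,F^Z)$ in $\lambda$ is the restriction of an equivariant class on $M$ if and only if
\begin{equation}\label{gkm}
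\iota^*F^Y\equiv F^Z\pmod\nu .
\end{equation}

We record a curve $C\subset M$ by $Q^\beta q^r$, where $\beta$ is the class of its image in $Y$ and $r=-E\cdot C$. Choose an integral additive function $\omega\geq n$ that is positive on ${\sf N}\setminus0$, and use the monoid of all $(\beta,r)$ with $r\geq-\omega(\beta)$. Since $M$ is projective over $\C$, the evaluation maps are proper. So a point $F$ of the equivariant cone $\cL_M$, expanded at $z=\infty$, has coefficients in the non-localized equivariant cohomology.

By virtual localization \cite{GP}, in the form used in \cite{Br}, the coefficients of $F^Y$ and $F^Z$ are rational in $z$. Their expansions at $z=0$ lie on the cones of $Y$ and $Z$ twisted by the normal bundles. The other finite poles come from fixed maps whose marked point $0$ is at an end of a $k$-fold cover of a fiber of $E$. Such a cover has $k$ automorphisms. Its moving deformations have weights $\pm j\nu/k$ for $1\leq j\leq k$, and its obstructions have weights $Z+j\nu/k$ for $0<j<k$. With $c_k=(-1)^{k-1}/((k-1)!\,k!)$, the corresponding principal parts of $F^Y$ and $F^Z$ are therefore
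\begin{gather}
\frac{q^k}{kz+\nu}\;\iota_*\Big[c_kz^{1-2k}\prod_{j=1}^{k-1}(Z-jz)\,F^Z\Big]_{z=-\nu/k},\label{rec1}\\
\frac{q^k}{kz-\nu}\;\Big[c_kz^{1-2k}\prod_{j=1}^{k}(Z+jz)\,\iota^*F^Y\Big]_{z=\nu/k}.\label{rec2}
\end{gather}

{\em Step 2: a candidate.} Write $n=n(\beta)$. Define a pair of series $F$ by the following coefficients of $Q^\beta q^r$, all others being zero:
\[ F^Y_{\beta,r}=\frac{A_\beta\prod_{j=1-r}^n(Z+jz)}{(n+r)!\,z^{n+r}\,(\nu)_r}\quad(r\geq-n),\qquad
F^Z_{\beta,r}=\frac{B_\beta}{r!\,z^r\,(-\nu)_{n+r}\,(\lambda)_{-r}}\quad(r\geq0). \]
These are the modifications (C4) of the series
\[ \sum_\beta A_\beta Q^\beta q^{-n}(1+q)^{n+Z/z}\qquad\mbox{and}\qquad e^{q/z}B, \]
which lie on the cones of $Y$ and $Z$ by (C2). So $F^Y$ and $F^Z$ lie on the twisted cones.

Suppose that $A_\beta,B_\beta$ are $n$-compatible. We claim that the coefficients $F_{\beta,r}$ then satisfy (\ref{gkm}), (\ref{rec1}) and (\ref{rec2}). We read the reciprocal of a negative factorial as zero.

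Put $\nu=-kz$, so that $\lambda=Z-kz$. By (\ref{id1}), both $(kz+\nu)F^Y_{\beta,r}$ and the corresponding numerator in (\ref{rec1}) become
\[ \iota_*\,\frac{(-1)^{k-1}B_\beta\prod_{j=1}^{r-1}(Z-jz)}{(k-1)!\,(r-k)!\,(n+r)!\,z^{n+2r-1}} .\]
Put $\nu=kz$. By (\ref{id2}), both $(kz-\nu)F^Z_{\beta,r}$ and the corresponding numerator in (\ref{rec2}) become
\[ \frac{(-1)^{k-1}B_\beta\prod_{j=k-r+1}^{k}(Z+jz)}{(k-1)!\,r!\,(n+r-k)!\,z^{n+2r-1}} .\]
Finally, (\ref{gkm}) follows by putting $\nu=0$ and using (\ref{id2}) with $k=0$.

{\em Step 3: comparison.} Now let $n=n(\delta)$. Make $A_\delta,B_\delta$ compatible by adding a term $\varepsilon$ to $B_\delta$ if $n\geq0$, and to $A_\delta$ if $n<0$. Let $\tilde F$ be the candidate built from the altered series, and put $r_0=\max(0,-n)$. Then $\tilde F=F$ in degrees below $(\delta,r_0)$. In degree $(\delta,r_0)$ we have
\[ \tilde F-F=\big(0,\ \varepsilon/(-\nu)_n\big)\quad(n\geq0),\qquad \tilde F-F=\big(\varepsilon/(\nu)_{-n},\ 0\big)\quad(n<0). \]

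By (\ref{gkm}), there is a point $F'\in\cL_M$ with the same polynomial part at $z=\infty$ as $\tilde F$ in degrees up to $(\delta,r_0)$. Let $\gamma\leq(\delta,r_0)$, and suppose that $F'=\tilde F$ in degrees below $\gamma$. By (\ref{rec1}) and (\ref{rec2}), $F'_\gamma$ and $\tilde F_\gamma$ have the same poles at $z\neq0$. Since $F'$ and $F$ lie on the same twisted cones, $F'_\gamma$ and $F_\gamma$ have the same polar part at $z=0$. So $\tilde F_\gamma-F'_\gamma$ is the polar part of $\tilde F_\gamma-F_\gamma$ at $z=0$.

By induction this holds for $\gamma=(\delta,r_0)$. Hence the coefficients of that polar part are polynomials in $\lambda$ satisfying (\ref{gkm}). If $n<0$, they tend to zero as $\lambda\to\infty$. If $n\geq0$, they are bounded and divisible by $\lambda-Z$. In both cases they vanish. Since $(\pm\nu)_{|n|}$ is invertible at $z=0$, the term $\varepsilon$ has no pole there. \QED

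\section{Quantum Stanley--Reisner relations}

We return to a maximal Fano pair $(X,D)$.

\begin{opr}
{\rm A {\em system of type} $n\in\Z^m$ is a collection of elements $A^I\in H(D_I)[z^{\pm1}]$, indexed by all subsets $I$, such that $A^I$ and $A^{I\cup j}$ are $n_j$-compatible whenever $j\notin I$. Its {\em principal component} is $A^N$, where $N=\{i:n_i<0\}$.}
\end{opr}

The principal component can be prescribed freely, and it determines the system. Indeed, by transversality,
\[ A^I=\iota_*\big(A^N|_{D_{I\cup N}}\big)\prod_{j\in I\setminus N}(D_j)_{n_j}\prod_{j\in N\setminus I}\ \prod_{c=1}^{-n_j-1}(D_j-cz), \]
where $\iota:D_{I\cup N}\to D_I$ is the inclusion. If $A^N$ is polynomial in $z$, then so is every $A^I$.

\begin{prop}\label{exist}
There is a unique collection of points $f^I\in\cL_{D_I}$ such that, for every $\beta\neq0$, the coefficients $f^I_\beta$ form a system of type $\bar\beta$ whose principal component has a prescribed polynomial part. The same holds for the monoid ${\sf P}\times\Z_{\geq0}$, with any additive extension of $\beta\mapsto\bar\beta$.
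\end{prop}

\Proof We use induction on $\beta$. The lower coefficients determine the polar parts $K^I$ of the $f^I_\beta$. Let $(A^I)$ be the system whose principal component is $K^N$ plus the prescribed polynomial. Pass from $N$ to $I\cup N$ by restrictions, and then to $I$ by direct images. Applying Proposition \ref{QL} at each step shows that $A^I-K^I$ is a polynomial. So we can, and must, take $f^I_\beta=A^I$. \QED

From now on, $f^I$ is the collection for which all prescribed polynomials are zero. It is defined over ${\bf Q}$. It is homogeneous of degree $1$, if on $D_I$ we give $Q^\beta$ the degree $\sum_{j\notin I}\beta_j$.

For $\beta\neq0$ the polynomial part of $f^\emptyset_\beta$ has degree $1-|\beta|\leq0$, so it lies in $H^0(X)$. It vanishes by normalization if $N=\emptyset$, and otherwise because $f^\emptyset_\beta$ is a direct image from $D_N$. Hence $f^\emptyset=zJ$, where $J$ is the small $J$-function of $X$. The same observation on direct images gives $\langle J\rangle=\Pi$.

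\begin{opr}
{\rm For $a\in\Z^m$ and $\ell\in\Z$, let $\cT_a^\ell$ be the space of collections $G=(G^I)$ with $G^I\in T_{f^I}$ such that:

(i) for every $\beta$, the coefficients $G^I_\beta$ form a system of type $\bar\beta-a$;

(ii) $G^I$ is homogeneous of degree $\ell+\sum_{j\notin I}a_j$.

We call $a$ the {\em weight} and $\ell$ the {\em level}. Put $\cT^\ell=\bigoplus_a\cT^\ell_a$ and $\cT=\bigoplus_\ell\cT^\ell$. Put ${\bf 1}=(f^I/z)\in\cT_0^0$.}
\end{opr}

Multiplication by $Q^\beta$ adds $\bar\beta$ to the weight, and multiplication by $z$ adds $1$ to the level. Put $\nabla_i=D_i+z\theta_{D_i}$. For $G$ of weight $a$ define
\[ (\vt_iG)^I=\begin{cases}G^I,&i\in I,\\(\nabla_i-a_iz)G^I,&i\notin I,\end{cases}\qquad
(y_iG)^I=\begin{cases}(\nabla_i-a_iz+z)G^I,&i\in I,\\G^I,&i\notin I.\end{cases}\]
By (C1) and (\ref{compat}), these are $\Lambda[z]$-linear operators on $\cT$. The operator $\vt_i$ raises $a_i$ by $1$ and preserves the level. The operator $y_i$ lowers $a_i$ by $1$ and raises the level by $1$. One has $[\vt_i,y_i]=z$, and all other commutators vanish. This module is an algebraic analogue of the deformed symplectic cohomology of \cite{PS}.

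For $e\in\Z^m$ write $e=e_+-e_-$ for the decomposition into positive and negative parts, $|e|$ for the sum of the entries, and $D_e=D_{\{i:\,e_i>0\}}$.

\begin{prop}\label{free}
The module $\cT$ is free over $\Lambda[z]$, and
\[ \cT/(z,\fm)\cT=\bigoplus_{e\in\Z^m}H(D_e). \]
A class of degree $k$ in $H(D_e)$ has weight $e$ and level $k+|e_-|$. On this quotient, $\vt_i$ acts as the identity, the restriction, or the product with $D_i$, according as $e_i>0$, $e_i=0$, or $e_i<0$. The operator $y_i$ acts as the identity if $e_i\leq0$.
\end{prop}

\Proof Let $\alpha$ run through a homogeneous basis of $H(D_e)$. Adjoin to ${\sf P}$ a generator $\epsilon$ with $\bar\epsilon=-e$. Apply Proposition \ref{exist}, prescribing $\alpha$ in degree $\epsilon$ and zero elsewhere. The part linear in $Q^\epsilon$ is an element $G_{e,\alpha}\in\cT$ of weight $e$, whose constant term has principal component $\alpha$.

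Let $G\in\cT_a^\ell$, and let $\beta$ be minimal with $G_\beta\neq0$. By (C1), the system $G_\beta$ is polynomial in $z$. So we can remove it by subtracting a unique combination of the elements $z^jQ^\beta G_{e,\alpha}$ with $e=a-\bar\beta$. The process stops, because $|\beta|=|a|-|e|\leq|a|+\ell$ and $X$ is Fano. Hence the $G_{e,\alpha}$ form a basis. The formulas for the action follow from the definitions. \QED

Put $P=\Lambda[\vt]$ and $\fa=\{g\in P:g{\bf 1}=0\}$. Theorem \ref{nondeg} will show that this is the ideal $\fa$ of the Introduction.

\begin{prop}\label{R}
The ring $R=P/\fa$ is isomorphic to $\cT^0$. The monomials supported on faces form a $\Lambda$-basis of $R$, and $R/\fm R=SR$. Every $g\in\fa$ satisfies $g(D_1,\ldots,D_m)=0$ in $QH(X)$.
\end{prop}

\Proof By Proposition \ref{free}, $\cT^0$ is free over $\Lambda$, and $\cT^0/\fm\cT^0=SR$. The graded Nakayama lemma, for the grading by $|a|$, gives the first two assertions.

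Put $\cM=H(X)\otimes\Lambda[z]$, and let $z\theta_h\in\cD$ act on $\cM$ by $z\theta_h+h\,*$, where $*$ is the quantum product. Then $\cM/z\cM=QH(X)$. Recall \cite{Gi1,CG} the fundamental solution $S={\rm id}+\sum_{\beta\neq0}S_\beta(z)Q^\beta$. It satisfies
\begin{equation}\label{S}
S\circ(z\theta_h+h\,*)=(z\theta_h+h)\circ S,\qquad S1=J,\qquad (S(-z)v,S(z)v')=(v,v')
\end{equation}
for the Poincar\'e pairing. It identifies the homogeneous elements of $\cM$ with those of $T_{zJ}$. Define $\rho:\cT\to\cM$ by $\rho(G)=S^{-1}G^\emptyset$. Then
\begin{equation}\label{rho}
\rho({\bf 1})=1,\qquad\rho(y_iG)=\rho(G),\qquad\rho(\vt_iG)\equiv D_i*\rho(G)\pmod z .
\end{equation}
This proves the last assertion. \QED

\section{Traces and rational curves on the strata}

\begin{opr}
{\rm Let $I$ be a face, and let $g\in R$ have weight $a$. Put
\[ \Tr_I(g)=\sum_\beta\big\langle(g{\bf 1})^I_\beta\big\rangle\,Q^\beta x^{a-\bar\beta}\ \in\ \C[x_i^{\pm1}:i\in I][[{\sf P}]], \]
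where the sum is over all $\beta$ with $\beta_j=a_j$ for $j\notin I$. By homogeneity the coefficients do not involve $z$.}
\end{opr}

Write $\CT$ for the constant term in the variables being removed. The definitions give the following properties.

\begin{itemize}
\item[(T1)] $\Tr_I$ is $\Lambda$-linear, and $\Tr_I(\vt_ig)=x_i\Tr_I(g)$ for $i\in I$. Modulo $\fm$, it is the homomorphism on $SR$ that kills $\vt_j$ for $j\notin I$.
\item[(T2)] $\Tr_I=\CT\circ\Tr_{I'}$ for faces $I\subset I'$.
\item[(T3)] If $b$ is supported outside $I$ and $\beta_j=b_j$ for $j\notin I$, then the coefficient of $Q^\beta x^{b-\bar\beta}$ in $\Tr_I(\vt^b)$ is $z^{|b|-1}\langle f^I_\beta\rangle\prod_jb_j!$.
\end{itemize}

In particular $\Tr_\emptyset=\Tr$. Since $\langle f^I_\beta\rangle=0$ when $\beta_j<0$ for some $j\notin I$, property (T3) can be written, with auxiliary variables $s_j$, as
\begin{equation}\label{gen}
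\frac1z\sum_\beta\langle f^I_\beta\rangle\,Q^\beta\prod_{i\in I}x_i^{-\beta_i}\prod_{j\notin I}s_j^{\beta_j}=\Tr_I\Big(\exp\sum_{j\notin I}s_j\vt_j/z\Big).
\end{equation}
We call $\Tr_I$ {\em multiplicative} if $\Tr_I/\Tr_I(1)$ is a ring homomorphism.

\begin{prop}\label{mult}
{\rm (i)} If $\sigma$ is a maximal face, then $\Tr_\sigma$ is multiplicative.

{\rm (ii)} If $|I|<d$, then $\Tr_I$ is not multiplicative, even after the specialization $Q^\beta\mapsto t^{|\beta|}$.
\end{prop}

\Proof (i) By (C3), the series (\ref{gen}) has the form $e^{w/z}\zeta$. It contains no positive powers of $z$, so $\zeta$ is independent of $z$. The coefficients of $z^0$ and $z^{-1}$ show that $\zeta=\Tr_\sigma(1)$ and $w=\sum s_jw_j$, where $w_j=\Tr_\sigma(\vt_j)/\zeta$. The remaining coefficients give $\Tr_\sigma(\vt^b)=\zeta\prod w_j^{b_j}$.

(ii) Suppose that the specialized trace is multiplicative. Put $x_i=s_j=1$ in (\ref{gen}). By (C3), $\langle f^I\rangle$ lies on the cone of a point.

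Let $o$ be a general point of the uniruled manifold $D_I$. Let $n$ be the least value of $|\beta|$ on rational curves in $D_I$ through $o$. Write $f^I=z+u+K(u)$, where $u\equiv0\pmod t$. The constant maps to $o$ contribute to $\langle K(u)\rangle$ exactly the series $K(\langle u\rangle)$ of a point. Hence the contribution of the nonconstant maps vanishes. Its coefficient of $t^n$ is
\[ \sum_\gamma z^{1-c(\gamma)}\langle\psi^{c(\gamma)-2}\pt\rangle^{D_I}_{0,1,\gamma},\qquad c(\gamma)=c_1(D_I)\cdot\gamma, \]
where $\gamma$ runs over the curve classes on $D_I$ with $|\gamma|=n$.

By minimality of $n$, a one-pointed stable map of such a class with marked point at $o$ has irreducible domain and is birational onto its image. It is free because $o$ is general. So these maps form a smooth projective variety of the expected dimension, and it is nonempty for some $\gamma$. By Kebekus (\cite{Ke}, Theorems 3.3 and 3.4), the maps are immersions at the marked point, and the tangent direction defines a finite morphism to ${\bf P}(T_oD_I)$. The class $\psi$ is the pullback of the hyperplane class, so it is ample. Thus all the above invariants are nonnegative, and at least one is positive. This is a contradiction. \QED

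We write $\Tr_\sigma=\zeta_\sigma\kappa_\sigma$, where $\zeta_\sigma=\Tr_\sigma(1)$ and $\kappa_\sigma$ is a ring homomorphism.

\section{Frobenius splitting and nondegeneracy}

\begin{theo}\label{nondeg}
If $g\in R$ and $\Tr(gR)=0$, then $g=0$. The ring $R$ is an integral domain.
\end{theo}

In characteristic $p$, we will show that the radical of the trace form is compatible with a Frobenius splitting in the sense of \cite{BK}. It plays the role of the splitting prime of Aberbach and Enescu \cite{AE}.

Specialize $Q^\beta\mapsto t^{|\beta|}$. This turns the rational form of $R$ into a graded ${\bf Q}[t]$-algebra, with $\vt_i$ and $t$ of degree $1$. The traces preserve the degree if each $x_i$ has degree $1$.

\begin{prop}\label{int}
This algebra and all the traces $\Tr_I$ are defined over $\Z[1/c]$ for some positive integer $c$.
\end{prop}

\Proof The finitely many relations that rewrite the minimal non-faces suffice to rewrite any monomial in the basis, because each use lowers the degree in $\vt$. Let $c$ be a common denominator of their coefficients.

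For $j\notin\sigma$ we have $\vt_j\prod_{i\in\sigma}\vt_i=t\,g_j(\vt,t)$, with $g_j$ defined over $\Z[1/c]$. Applying $\kappa_\sigma$ determines the series $\kappa_\sigma(\vt_j)$ recursively. They are defined over $\Z[1/c]$ and divisible by $t$.

It remains to treat $\zeta_\sigma$, which has degree $0$ and equals $1$ modulo $t$. A monomial $t^nx^k$ of degree $0$ with $n>0$ has $k_i<0$ for some $i\in\sigma$. Let $\sigma'$ be the other maximal face containing $\sigma\setminus i$. By (T2),
\[ \CT\big(x_i^{-k_i}\zeta_\sigma\big)=\Tr_{\sigma\setminus i}\big(\vt_i^{-k_i}\big)=\CT\big(\kappa_{\sigma'}(\vt_i)^{-k_i}\zeta_{\sigma'}\big). \]
This expresses the coefficient of $t^nx^k$ in $\zeta_\sigma$ integrally through $\zeta_{\sigma'}$ modulo $t^n$. Induction on $n$ finishes the proof. \QED

Fix a prime $p\nmid c$ so large that Proposition \ref{mult}(ii) remains true modulo $p$ for all $I$. Let $A$ be the resulting graded ${\bf F}_p[t]$-algebra. Its traces take values in $B_I={\bf F}_p[x_i^{\pm1}:i\in I][[t]]$.

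\begin{prop}\label{glue}
Let $g_\sigma\in B_\sigma$ be homogeneous of the same degree. Assume that for every wall $I=\sigma\cap\sigma'$ and every $h\in A$,
\[ \CT\big(g_\sigma\kappa_\sigma(h)\big)=\CT\big(g_{\sigma'}\kappa_{\sigma'}(h)\big)\quad\mbox{in }B_I. \]
Then there is a unique $g\in A$ with $\Tr_\sigma(g)=g_\sigma$ for all $\sigma$.
\end{prop}

\Proof By (T2), the family $\Tr_\sigma(g)$ satisfies the conditions for any $g\in A$. Consider the conditions modulo $t$. Taking $I=\sigma\setminus i$ and $h=\vt_i^k$ with $k>0$ shows that $g_\sigma$ contains no negative power of $x_i$. Taking $h=1$ shows that the polynomials $g_\sigma$ agree on the walls. By Proposition \ref{strata}, they come from a unique element of $SR$.

Subtract a homogeneous lift of this element, divide by $t$, and repeat. The degree drops at each step. A family of negative degree is zero modulo $t$ by the above, and hence is zero. Uniqueness follows from uniqueness modulo $t$. \QED

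Let $C$ be the operator on $B_I[1/t]$ that sends $t^nx^k$ to $t^{n/p}x^{k/p}$ if all exponents are divisible by $p$, and to zero otherwise. It commutes with $\CT$, and $C(h^pg)=hC(g)$. So $C$ preserves the conditions of Proposition \ref{glue}. We obtain an additive map $\Phi$ on $A[1/t]$ such that
\begin{equation}\label{Phi}
\Tr_I\circ\Phi=C\circ\Tr_I,\qquad\Phi(h^pg)=h\Phi(g),\qquad\Phi(t^nA)\subset t^{\lceil n/p\rceil}A\quad(n\in\Z).
\end{equation}
On $A/tA=SR$, it sends $\vt^k$ to $\vt^{k/p}$ if $p$ divides $k$, and to zero otherwise.

We call a proper homogeneous ideal $\fb\subset A$ {\em compatible} if $\Phi(\fb)\subset\fb$ and $A/\fb$ has no $t$-torsion. Write $\vt_I=\prod_{i\in I}\vt_i$. A {\em face of} $\fb$ is a face $I$ with $\vt_I\notin\fb+tA$. The empty set is always a face of $\fb$.

\begin{prop}\label{kill}
If $I$ is a face of a compatible ideal $\fb$, then $\Tr_I(\fb)=0$.
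\end{prop}

\Proof Suppose that a monomial $\vt^k$ supported in $I$ occurs in the reduction of some $g\in\fb$ modulo $t$. For large $e$, the element $\Phi^e(\vt_I^{p^e}\vt^{-k}g)\in\fb$ is then a nonzero multiple of $\vt_I$ modulo $t$. This is excluded. By (T1), we conclude that $\Tr_I(\fb)\subset tB_I$.

Now take $g\in\fb$ and a monomial $t^nx^k$ of $B_I$. For large $e$, the element
\[ g'=\Phi^e\big(t^{-n}\vt_I^{p^e}\vt^{-k}g\big) \]
lies in $A\cap\fb[1/t]=\fb$, by (\ref{Phi}). The coefficient of $t^0\prod_{i\in I}x_i$ in $\Tr_I(g')$ is the coefficient of $t^nx^k$ in $\Tr_I(g)$. Hence that coefficient vanishes. \QED

{\em Proof of Theorem \ref{nondeg}.} Suppose that the trace form on $R$ is degenerate. Then finitely many rows of the matrix $\Tr(\vt^k\vt^l)$, indexed by basis monomials, are linearly dependent. This is a vanishing of minors, so it persists over ${\bf F}_p[t]$. Hence the ideal
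\[ \fb=\{g\in A:\Tr(gA)=0\} \]
is nonzero. It is compatible, because $\Tr(1)=1$ and $\Tr(h\Phi(g))=C(\Tr(h^pg))$. Let $I$ be a face of $\fb$ that is not contained in a larger one. By Proposition \ref{kill}, $\Tr_I$ factors through $A/\fb$.

Assume that $|I|<d$. For $j\notin I$ we have $\vt_j\vt_I\in\fb+tA$. So the $t$-adic completion of $(A/\fb)[\vt_I^{-1}]$ is a quotient of $B_I$, with $x_i\mapsto\vt_i$. By (T1), $\Tr_I$ extends to a $B_I$-linear map from this quotient to $B_I$, which sends $1$ to a unit. Such a map is multiplicative. This contradicts the choice of $p$.

Hence $I=\sigma$ is maximal, and $\fb\subset\ker\kappa_\sigma$. By (T2), $\ker\kappa_{\sigma'}\subset\fb$ for every maximal face $\sigma'$. All these kernels are minimal primes of $A$: we have $\dim A=d+1$, and the image of $\kappa_{\sigma'}$ is a domain containing the independent elements $t$ and $x_i$, $i\in\sigma'$. So all the kernels equal $\fb$. Their intersection is zero by Proposition \ref{glue}. This contradiction proves nondegeneracy.

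Finally, (T2) now shows that $\kappa_\sigma$ is injective on $R$. So $R$ is a domain. \QED

\begin{coro}\label{GS}
The Gross--Siebert mirror algebra $R'$ of $(X,D)$ is isomorphic to $R$, and its trace form is nondegenerate.
\end{coro}

\Proof By \cite{GS}, $R'$ is a free $\Lambda$-module, graded by the weights in $\Z^m$, with $R'/\fm R'=SR$. So the monomials in the theta functions $\vt_{D_i}$ that are supported on faces form a basis. By \cite{J1}, Section 1, the trace of $\prod\vt_{D_i}^{a_i}$, that is, its coefficient of $\vt_0$, equals $\sum_{\bar\beta=a}N_\beta Q^\beta$. Thus $\Tr$ vanishes on the kernel of $P\to R'$. By Theorem \ref{nondeg}, this kernel lies in $\fa$. The resulting map $R'\to R$ takes a basis to a basis. \QED

\section{Quantum cohomology rings}

Consider the $\cD$-linear map $v\mapsto\langle Sv\rangle$ on $\cM$. It sends $1$ to $\Pi$. Let $\cK$ be its kernel. This is a graded submodule, and $\cM/\cK$ is torsion free over $\Lambda[z]$.

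\begin{prop}\label{field}
There is a prime ideal $\fq\subset QH(X)$ such that $QH(X)_\fq$ is a field and the image of $\cK$ in $QH(X)$ lies in $\fq$.
\end{prop}

\Proof
{\em Step 1.} Put $\cS=\cT/z\cT$. This is a module over the commutative ring $P[y]$. By Proposition \ref{free}, it is free over $\Lambda$, and each of its levels is finitely generated over $P$. Fix a maximal face $\sigma$, and let $\eta\supset\fa$ be the prime ideal of $P$ generated by $\fm$ and the $\vt_j$ with $j\notin\sigma$.

Proposition \ref{free} shows that the map
\[ R_\eta[y_j:j\notin\sigma]\to\cS_\eta,\qquad 1\mapsto{\bf 1}, \]
is bijective modulo $\fm$. By Nakayama's lemma and flatness, applied at each level, it is bijective. Let $L$ be the fraction field of $R$. Localizing further at the prime $\fa$, we get
\begin{equation}\label{generic}
\cS_\fa=L[y_j:j\notin\sigma]\cdot{\bf 1}.
\end{equation}

No element $y_i{\bf 1}$ vanishes in $\cS_\fa$. Otherwise $gy_i{\bf 1}=zg'{\bf 1}$ for some $g,g'\in P$ with $g\notin\fa$. Applying any $F\in\fa$, and using $[F,y_i]=z\,\partial F/\partial\vt_i$, gives $\partial F/\partial\vt_i\in\fa$. Choose a maximal face $\sigma'$ not containing $i$, and $F\in\fa$ congruent to $\vt_i\vt_{\sigma'}$ modulo $\fm$. Then $\partial F/\partial\vt_i\equiv\vt_{\sigma'}$, which is nonzero in $SR$. This is a contradiction.

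{\em Step 2.} Let $\alpha$ have degree $k$. The map $\rho$ takes the basis element $z^jQ^\beta G_{e,\alpha}$ to an element of degree $j+k+|e_+|+|\beta|$. If this degree is fixed and all entries of the weight $e+\bar\beta$ are sufficiently negative, then $e\leq0$, and $\rho(G_{e,\alpha})\equiv\alpha\pmod\fm$. So, in each fixed degree, $\rho$ maps the elements of any sufficiently negative weight bijectively onto $\cM$.

By (\ref{rho}), the rule $G\mapsto y^{-a}\rho(G)$ on weight $a$ therefore gives an isomorphism
\[ \cS[y_1^{-1},\ldots,y_m^{-1}]\cong QH(X)[y_1^{\pm1},\ldots,y_m^{\pm1}]. \]
It sends ${\bf 1}$ to $1$. The right side is a $P[y]$-algebra through $\vt_i\mapsto D_i/y_i$ and $Q^\beta\mapsto Q^\beta y^{-\bar\beta}$. By Step 1, its localization at $\fa$ is an integral domain. So we obtain a flat homomorphism from $QH(X)$ to a field. Let $\fq$ be its kernel. A flat local homomorphism is injective, so $QH(X)_\fq$ is a field.

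{\em Step 3.} Let $\cK'\subset\cT$ be spanned by the elements $G\in\cT_a^\ell$ with $\rho(G)\in\cK$. It is stable under $P$ and the $y_i$. If $zG\in\cK'$, then $G\in\cK'$.

Suppose that the image of $\cK$ is not contained in $\fq$. By Step 2, some $G\in\cK'\cap\cT^\ell$ has nonzero image in $\cS_\fa$. Take $\ell$ minimal. By (\ref{generic}), after multiplying by an element of $P\setminus\fa$ we can write $G=\gamma{\bf 1}+zG'$. Here $\gamma$ is a form of degree $\ell$ in the $y_j$, $j\notin\sigma$, with coefficients in $P$ that do not all lie in $\fa$.

Assume that $\ell>0$. For $F\in\fa$, the element $FG$ is divisible by $z$. The quotient $FG/z$ lies in $\cK'\cap\cT^{\ell-1}$, and its image in $\cS_\fa$ is
\[ \sum_{j\notin\sigma}\frac{\partial F}{\partial\vt_j}\,\frac{\partial\gamma}{\partial y_j}\cdot{\bf 1}. \]
For each $k\notin\sigma$, choose $F_k\in\fa$ congruent to $\vt_k\vt_\sigma$ modulo $\fm$. The matrix $(\partial F_k/\partial\vt_j)_{j,k\notin\sigma}$ is invertible over $P_\eta$. So one of these images is nonzero, which contradicts the minimality of $\ell$.

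Hence $\ell=0$, and $G=g{\bf 1}$ with $0\neq g\in R$. Then $gR{\bf 1}\subset\cK'$, which gives $\Tr(gR)=0$. This contradicts Theorem \ref{nondeg}. \QED

Choose a total group order on the lattice of curve classes that refines the order by $|\beta|$. Let ${\bf F}$ be the field of series $\sum c_\beta Q^\beta$ with $c_\beta\in\C(z)$ and well-ordered support.

\begin{prop}\label{const}
Let $\cM'\subset\cM$ be a $\cD$-submodule. Then the ${\bf F}$-span of $S\cM'$ equals $V(\cM')\otimes_{\C(z)}{\bf F}$, for a subspace $V(\cM')\subset H(X)\otimes\C(z)$ that is stable under multiplication by divisors.
\end{prop}

\Proof By (\ref{S}), the span is stable under all operators $h+z\theta_h$. Choose a basis in which each divisor sends every basis vector into the span of the later ones. If the span is nonzero, take a vector $w$ in it whose first nonzero coordinate is as late as possible and equals $1$. Then $(h+z\theta_h)w=0$ for all $h$. Since $h$ is nilpotent, $w_\beta=0$ for $\beta\neq0$. So $w$ is constant and is killed by all divisors. Divide by the line through $w$ and repeat. \QED

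\begin{theo}\label{perp}
For every maximal Fano pair, $\pt\notin V(\cK)$.
\end{theo}

\Proof Let $\cK^\perp\subset\cM$ be the orthogonal complement of $\cK$ for the perfect pairing $(v(-z),v'(z))$. Suppose that $\pt\in V(\cK)$. By (\ref{S}), every $v\in\cK^\perp$ satisfies $\langle Sv\rangle=(Sv,\pt)=0$. Thus $\cK^\perp\subset\cK$.

Localize $\Lambda[z]$ at the prime ideal $(z)$. Over this discrete valuation ring $\cK$ is a direct summand of $\cM$, so taking orthogonal complements commutes with reduction modulo $z$. Hence the reduction of $\cK$, a subspace of $QH(X)\otimes{\rm Frac}\,\Lambda$, contains its own orthogonal complement.

By Proposition \ref{field}, this subspace lies in the ideal generated by $\fq$. Let $e$ be the idempotent of the field factor $QH(X)_\fq$. Then $e\fq=0$, so $e$ is orthogonal to that ideal. It follows that $e$ belongs to that ideal, which is absurd. \QED

\begin{theo}\label{main}
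Let $(X,D)$ be a maximal Fano pair such that $H(X)$ is generated by divisors. Then $\cM$ is isomorphic to $\cD\cdot\Pi$, with $1$ corresponding to $\Pi$. The homomorphism
\[ \Lambda\otimes{\rm Sym}\,H^2(X,\C)\to QH(X) \]
is surjective, and its kernel consists exactly of the limits of recurrences.
\end{theo}

\Proof The subspace $V(\cK)$ is now an ideal of $H(X)\otimes\C(z)$. By Poincar\'e duality, every nonzero ideal contains $\pt$. So Theorem \ref{perp} gives $\cK=0$. By the graded Nakayama lemma, $\cM=\cD\cdot1$. Hence $\cM$ is the quotient of $\cD$ by the left ideal of recurrences. Reduction modulo $z$ gives the presentation. \QED

\begin{coro}\label{all}
Under the same assumptions, $\cM$ has no nonzero $\cD$-submodule of smaller rank. The cup product, the classes $D_i$ and the numbers $N_\beta$ determine all genus zero Gromov--Witten invariants of $X$ with insertions in $H(X)$.
\end{coro}

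\Proof If $\cM'$ has smaller rank, then $V(\cM')$ is a proper ideal, so its elements have no component in $H^0(X)$. Hence $\cM'\subset\cK=0$.

We claim that $J$ is the only series $J'=1+\sum_{\beta\neq0}J'_\beta Q^\beta$ annihilated by all recurrences, where $z\theta_h$ acts as $h+z\theta_h$. By Theorem \ref{main}, such a series defines a $\cD$-linear map $S'$ on $\cM$ with $S'1=J'$. The operator $U=S'S^{-1}$ commutes with all $h+z\theta_h$. So $(z\,h\cdot\beta+{\rm ad}\,h)U_\beta=0$, and $U$ is constant. It commutes with divisors and fixes $1$, so it is the identity.

The series $J$ determines $S\cM=\cD\cdot J$. For $\alpha\in H(X)$, the series $S\alpha$ is the unique element of $S\cM$ of the form $\alpha+O(1/z)$. This determines $S$, and hence the small quantum product. The first reconstruction theorem of \cite{KM} gives the remaining invariants. \QED

\begin{rem}
{\rm If $H(X)$ is generated by divisors and $QH(X)$ is known to be generically semisimple, then the duality argument in Theorem \ref{perp} gives $\cK=0$ directly. We have assumed no semisimplicity. Theorem \ref{nondeg} takes its place.}
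\end{rem}

\section{Examples}

\begin{exam}\label{toric}
{\rm Let $X$ be a toric Fano manifold with ray generators $v_1,\ldots,v_m$, and let $D$ be the toric boundary. Curve classes are the linear relations $\sum\beta_iv_i=0$, and $N_\beta=1$ for every nonnegative relation. So $\Tr(\vt^a)$ equals $Q^a$ if $\sum a_iv_i=0$, and is zero otherwise. By Theorem \ref{nondeg}, $\fa$ contains the binomials
\[ \vt^a-Q^\beta\vt^b,\qquad a-b=\bar\beta,\quad\beta\in{\sf P}. \]
For every linear form $l$, the class $\sum l(v_i)D_i$ is zero. Modulo $\fm$, these two kinds of relations present $H(X)$. So they present $QH(X)$, and we recover Batyrev's ring. The element $\sum\vt_i\in R$ is, up to a constant, his Laurent polynomial.}
\end{exam}

\begin{exam}\label{flag}
{\rm Let $X\subset{\bf CP}^2\times{\bf CP}^2$ be the flag threefold, with hyperplane classes $h_1,h_2$. Take general members $D_1,D_2$ of $|h_1|$ and $D_3,D_4$ of $|h_2|$. This is a maximal Fano pair, and $N_{(a,b)}=\binom{a+b}{a}$ by \cite{Gi1}. Pascal's rule gives
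\[ R=\Lambda[\vt]/(\vt_1\vt_2\vt_3\vt_4-Q_1\vt_3\vt_4-Q_2\vt_1\vt_2), \]
and every fiber of ${\rm Spec}\,R$ is singular at the origin. The numbers $c_{a,b}=N_{(a,b)}/(a!\,b!)^2$ satisfy
\[ (a^2-ab+b^2)\,c_{a,b}=c_{a-1,b}+c_{a,b-1},\qquad a^3c_{a,b}=(a+b)\,c_{a-1,b}. \]
The limits of these recurrences give
\[ h_1^2-h_1h_2+h_2^2=Q_1+Q_2,\qquad h_1^3=Q_1(h_1+h_2), \]
which is the presentation of Givental and Kim \cite{GK}. When $Q_1+Q_2=0$, this ring has a local factor at $h_1=h_2=0$. It lies over the singular point of the mirror.}
\end{exam}

\end{document}
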